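\documentclass[a4paper]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}{Definition}

\newcommand{\tO}{\widetilde O}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\D}{{\cal D}}
\newcommand{\J}{{\cal J}}
\newcommand{\T}{{\cal T}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\robust}{\textsc{robust}}
\DeclareMathOperator{\spn}{span}

\title{Subquadratic All-Pairs Reachability Oracles for Sparse Digraphs\\ under Multiple Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study data structures that store a directed graph $G$ with $m$ edges and decide, for any two vertices $x,y$ and any set $F$ of at most $k$ failed vertices or edges, whether $x$ reaches $y$ in $G-F$. Even for sparse graphs and one failure, the known solutions need either quadratic space or linear query time.
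\begin{itemize}
\item We give an oracle of size $O(m^{1.999})$ with query time $k^{O(k)}m^{0.98}$. Neither exponent depends on $k$. Queries are deterministic and are answered correctly for every failure set.
\item The main step is a general reduction that eliminates the failures. Up to factors $k^{O(k)}m^{\eta}$, for any constant $\eta>0$, fault-tolerant reachability in arbitrary digraphs is no harder than reporting a small cut between two vertices of a \emph{static acyclic} graph.
\end{itemize}
We answer the resulting cut queries by a pruned search that uses network coding and the thin matrix product data structure of Alman and Vassilevska Williams.
\end{abstract}

\section{Introduction}

How compactly can the reachability information of a directed graph be stored when parts of the graph may fail? For a single source, Baswana, Choudhary and Roditty~\cite{BCR16} showed that $O(2^kn)$ edges suffice to tolerate $k$ failures. Chakraborty and Choudhary~\cite{CC20} took the question beyond a single source. They gave the first subquadratic structure for strong connectivity under $k$ failures, and began the study of arbitrary sets of pairs. We consider the most general form of the question, in which the source, the destination and the failures all arrive with the query.

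\begin{definition}[Fault-tolerant Reachability Oracle]
A \emph{$k$-FT reachability oracle} for a digraph $G=(V,E)$ is a data structure that, given $x,y\in V$ and $F\subseteq V\cup E$ with $|F|\le k$, reports whether $G-F$ contains a path from $x$ to $y$.
\end{definition}

There are two standard solutions for a graph with $n$ vertices and $m$ edges. One can store $G$ and search it in $O(m)$ time. Or one can use the algebraic oracle of van den Brand and Saranurak~\cite{BS19}, which has $\mathrm{poly}(k)$ query time and size $\tO(n^2)$. Dense graphs require $\Omega(n^2)$ bits, but for sparse graphs there is room in between. Without failures, this gap is the subject of a well-known question of P\u{a}tra\c{s}cu~\cite{Pat11} (see also~\cite{GKLP17}). With failures there are $\Omega(n^{k+2})$ possible queries for constant $k$, rather than $n^2$. We show that both standard bounds can still be beaten simultaneously.

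\begin{theorem}\label{thm:main}
For every $k\ge2$, every digraph with $m$ edges has a $k$-FT reachability oracle of size $O(m^{1.999})$ and worst-case query time $k^{O(k)}m^{0.98}$. It can be built in expected polynomial time. Its query algorithm is deterministic and always correct.
\end{theorem}

Thus for $m=\tO(n)$ the size is truly subquadratic and the query time is truly sublinear, for every constant $k$ and even for $k=o(\log n/\log\log n)$. We know of no earlier oracle with these two properties that tolerates even one failure.

The usual way to make a static structure fault-tolerant is to build it on many random subgraphs~\cite{WY13}. This gives savings in the exponent that vanish as $k$ grows, as in the $n^{2-1/k}$ bound of~\cite{CC20}. We avoid this loss by reducing to a different static problem. Let $\lambda(x,y)$ denote the maximum number of edge-disjoint paths from $x$ to $y$.

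\begin{definition}[Cut Oracle]
A \emph{$k$-cut oracle} for a directed multigraph takes two distinct vertices $x,y$. It either returns a set of at most $2k$ edges that meets every $x$--$y$ path, or answers \robust. The latter is allowed only if $\lambda(x,y)>k$.
\end{definition}

\begin{theorem}\label{thm:reduction}
Fix a constant $\eta>0$. Suppose that acyclic multigraphs with at most $N$ vertices and maximum degree $O(k)$ have $k$-cut oracles of size $\sigma(N,k)\ge N$ and query time $\theta(N,k)$. Then every digraph with $m$ edges has a $k$-FT reachability oracle of size $O(m^\eta)\cdot\sigma(N,k')$ and query time $k^{O(k)}m^\eta\cdot\theta(N,k')$, where $N=O(m\log m)$ and $k'=O(k)$. The reduction is deterministic and takes polynomial time.
\end{theorem}

A cut oracle has only $N^2$ possible queries. So it is enough to answer most of them quickly and to tabulate the rest, which would be hopeless for the original queries. We use this to prove the following.

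\begin{theorem}\label{thm:cut}
Every acyclic multigraph with $N$ vertices and maximum degree $O(k)$ has a deterministic $k$-cut oracle of size $2^{O(k)}N^{1.997}$ and query time $2^{O(k)}N^{0.975}$. It can be built in expected time $2^{O(k)}N^{O(1)}$.
\end{theorem}

The contribution of this paper is the tolerance to failures, that is, Theorems~\ref{thm:main} and~\ref{thm:reduction}. Theorem~\ref{thm:cut} is the failure-free tool that we need, and we prove it in full. It depends essentially on a recent data structure of Alman and Vassilevska Williams~\cite{AV26}.

\subsection{Related Work}

Previous compact fault-tolerant oracles for digraphs restrict either the query or the graph. For a fixed source and two failures, Choudhary~\cite{Cho16} obtained linear size and constant query time. For a fixed pair and constant $k$, Ahi et al.~\cite{ACPPS} obtained near-linear size and logarithmic query time. For a set $\cal P$ of pairs and two failures, Chakraborty, Chatterjee and Choudhary~\cite{CCC22} obtained size $O(n\sqrt{|{\cal P}|})$, which is quadratic for all pairs. Italiano, Karczmarz and Parotsidis~\cite{IKP21} handle all pairs in planar digraphs under one failure.

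For strong connectivity, Hoppenworth, Saranurak and Wang~\cite{HSW25} improved the preservers of~\cite{CC20} to $O(k4^kn\log n)$ edges. Lee and Fan~\cite{LF26} showed that this is optimal for every constant $k\ge2$. Anand, Saranurak and Wang~\cite{ASW26} decide whether the whole graph $G-F$ is strongly connected, with size $n^{1+o(1)}$ and query time $n^{o(1)}$ for constant $k$. These results do not give one-way reachability between arbitrary vertices.

\subsection{Technical Overview}

\subparagraph{Acyclic graphs}
Let $f$ and $g$ be the first and the last failure between $x$ and $y$ in a topological order. We ask for a small $x$--$y$ cut located between $f$ and $g$. If there is none, then $k$ failures cannot separate $x$ from $y$. Otherwise a surviving path must use one of the few cut vertices, and we recurse on both sides of each. Every subproblem contains fewer failures. We cannot afford a cut oracle for every pair $(f,g)$, so we round $f$ relative to $x$, and $g$ relative to $y$, to one digit in a large base. Each recursive step then removes a failure or fixes a digit.

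\subparagraph{General graphs}
We order the vertices along a hierarchy of strongly connected clusters of constant depth. The clusters form a DAG in which a failure destroys only a constant number of nodes. This DAG misses only the backward edges of destroyed clusters. Their heads lie in a few trees, whose edges stand for closed walks of low congestion. The failures break these trees into few strongly connected pieces, and we query the DAG for every two pieces. The hierarchy is a simple relative of the directed expander hierarchy of Bernstein et al.~\cite{BBST24}, which was applied to fault tolerance in~\cite{HSW25}. Representing pieces of trees by intervals follows Duan and Pettie~\cite{DP10}.

\subparagraph{Cut oracle}
We search from $x$ and prune with the help of $H$ random landmarks. Pruning by landmarks goes back to Goldberg and Harrelson~\cite{GH05}, and reusing known negative answers is also the idea of Larsen and Williams~\cite{LW17}. For us each landmark has a small cut towards $y$, which we encode as a subspace of dimension at most $k$. The subspaces of the landmark cuts that lie between a vertex $z$ and $y$ intersect in a summary of all paths from $z$ to $y$. For most pairs $(x,y)$, these summaries confine the search to roughly $N/H$ vertices. Computing a summary directly takes time $H$, which would cancel the gain. We express it through a few entries of thin matrix products, and these can be read in time below $\sqrt H$ by~\cite{AV26}.

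\section{Preliminaries and Tools}

We work on a word RAM with words of logarithmic length, and measure size in words. We assume that $G$ has no isolated vertices. Subdividing each edge turns edge failures into vertex failures, so from now on only vertices fail, and $x,y\notin F$. We use the following notation.
\begin{itemize}
\item $G[A]$~:~ The subgraph induced by the vertex set $A$.
\item $\delta^+(A)$, $\delta^-(A)$~:~ The edges leaving and entering $A$.
\item $\mu_y(X)$~:~ For an edge set $X$, the maximum number of edge-disjoint paths that start with an edge of $X$ and end at $y$. By Menger's theorem it equals the least size of an edge set meeting all such paths. It is the rank function of a matroid (a gammoid), so it is monotone and submodular.
\item $L^\perp$~:~ The subspace orthogonal to $L\subseteq\Fp^K$ under the standard bilinear form.
\end{itemize}
We abbreviate strongly connected component to SCC. Two results are used as black boxes.

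\begin{theorem}[{\cite[Theorem 3]{AV26}}]\label{thm:av}
Let $N\ge D^{18}$, and let $X\in\mathbb Z^{N\times D}$ and $Y\in\mathbb Z^{D\times N}$ have entries of absolute value $N^{O(1)}$. After deterministic preprocessing in time, and hence space, $O(N^2/D^{0.063})$, any entry of $XY$ can be computed deterministically in time $O(D^{0.437})$.
\end{theorem}

\begin{theorem}[\cite{KW20}]\label{thm:kw}
Let $S,T$ be vertex sets of a digraph, and let $r$ be the size of a minimum $(S,T)$-vertex cut, where cuts may intersect $S$ and $T$. There is a set $Z$ of $O(|S|\,|T|\,r)$ vertices that contains a minimum $(A,B)$-vertex cut for every $A\subseteq S$ and $B\subseteq T$. It can be found in randomized polynomial time, with exponentially small error probability.
\end{theorem}

We also need random linear network coding~\cite{Ho06,CLL13}. Fix an $N$-vertex acyclic multigraph, a vertex $y$, a dimension $K$ and a prime $p$. Give each edge $e$ entering $y$ an independent uniform vector $\phi_y(e)\in\Fp^K$. In reverse topological order, give every other edge $(u,v)$ an independent random linear combination of the vectors of the edges leaving $v$.

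\begin{lemma}\label{lem:coding}
\begin{enumerate}
\item[(a)] If $y\notin S$ and the tail of $e$ lies in $S$, then $\phi_y(e)\in\spn\phi_y(\delta^+(S))$.
\item[(b)] For each fixed edge set $X$, we have $\dim\spn\phi_y(X)=\min\{K,\mu_y(X)\}$ with probability at least $1-KN/p$.
\end{enumerate}
\end{lemma}
\begin{proof}
By induction in reverse topological order, $\phi_y(e)\in\spn\phi_y(Y)$ whenever $Y$ meets all paths that start with $e$ and end at $y$. This gives (a) and the upper bound in (b). Now take $r=\min\{K,\mu_y(X)\}$ edge-disjoint paths from $X$ to $y$. The first $r$ coordinates of the vectors of their first edges form a matrix, whose determinant is a polynomial of degree at most $KN$ in the random choices. It equals $1$ if we put unit vectors on the last edges of the paths, coefficient $1$ along the paths, and $0$ elsewhere. The Schwartz--Zippel lemma gives (b).
\end{proof}

\section{Reachability Oracles from Cut Oracles}

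In this section we prove Theorem~\ref{thm:reduction}, first for acyclic graphs and then in general.

\subsection{Construction for acyclic graphs}

\begin{lemma}\label{lem:dag}
Let $h\ge1$ be a constant integer, and let $\D$ be a DAG with at most $N$ vertices and edges. One can construct $O(N^{2/h})$ acyclic multigraphs, each with $O(N)$ vertices and maximum degree $O(k)$, so that reachability in $\D$ under $k$ vertex failures is decided by $k^{O(k)}$ queries to their $k$-cut oracles and $k^{O(k)}$ further time.
\end{lemma}

We may assume that all in-degrees and out-degrees of $\D$ are at most two, by replacing the edges at each vertex with binary trees whose new vertices never fail. Identify the vertices with integers $0,1,2,\ldots$ in topological order. Write them with $h$ digits in base $b=O(N^{1/h})$, and let $v[d]$ be the digit of $v$ with weight $b^d$. A \emph{$d$-block} is an interval of the form $[tb^d,(t+1)b^d)$ with $t$ an integer. A \emph{bundle} is a set of $2k+1$ parallel edges. A set returned by a $k$-cut oracle never contains a whole bundle.

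\paragraph*{Construction of the multigraphs}
Let $R_0$ be $\D$ with each edge replaced by a bundle. For each \emph{type} $\tau=(d,s,d',s')$, where $0\le d,d'<h$ and $0\le s,s'<b$, we define a multigraph $R_\tau$. Each vertex $v$ of $\D$ gives four vertices $v^L,v^-,v^+,v^R$ and a single edge $e_v=(v^-,v^+)$. Each edge $(u,v)$ of $\D$ gives the following bundles:
\begin{itemize}
\item from each of $u^L,u^+$ to each of $v^-,v^R$;
\item from $u^L$ to $v^L$, if $u$ and $v$ lie in the same $(d+1)$-block and $v[d]<s$;
\item from $u^R$ to $v^R$, if $u$ and $v$ lie in the same $(d'+1)$-block and $u[d']>s'$.
\end{itemize}
These $(hb)^2+1$ multigraphs are acyclic and have the required size and degrees.

\paragraph*{Query procedure}
Consider a query $(x,y,F)$. We may assume $x<y$. If $F\cap[x,y]=\emptyset$, then $x$ reaches $y$ exactly when the oracle of $R_0$ answers \robust.

Otherwise let $f$ and $g$ be the smallest and the largest element of $F\cap[x,y]$. Let $d$ be the highest digit position at which $x$ and $f$ differ, and let $d'$ be the highest at which $g$ and $y$ differ. Let $i$ be the first element of the $d$-block of $f$, and let $j$ be the last element of the $d'$-block of $g$. Then
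$$x<i\le f\le g\le j<y,$$
and the intervals $[x,i)$ and $(j,y]$ contain no failure. We query the pair $(x^L,y^R)$ in $R_\tau$, where $\tau=(d,f[d],d',g[d'])$.
\begin{enumerate}
\item If the answer is \robust, report that $x$ reaches $y$.
\item If the answer is an edge set $X$, let $C=\{c\in[i,j]\setminus F: e_c\in X\}$. Report that $x$ reaches $y$ if and only if, for some $c\in C$, both recursive queries $(x,c,F)$ and $(c,y,F)$ are positive.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:dag}]
The elements $v\ge x$ of the $(d+1)$-block of $x$ with $v[d]<f[d]$ form exactly the interval $[x,i)$. Hence every $v^L$ reachable from $x^L$ has $v\in[x,i)$, and every edge of $\D[[x,i)]$ has a bundle between the $L$-copies of its ends. Symmetrically, every $v^R$ that reaches $y^R$ has $v\in(j,y]$, and every edge inside $(j,y]$ has a bundle between the $R$-copies.

In case 1, some $x^L$--$y^R$ path avoids the at most $k$ edges $e_v$ with $v\in F$. Its $L$-copies and $R$-copies are copies of non-failed vertices, so it projects to an $x$--$y$ path of $\D-F$.

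In case 2, take any $x$--$y$ path of $\D-F$. Lift it to $R_\tau$, using $v^L$ for $v<i$, the edge $e_v$ for $i\le v\le j$, and $v^R$ for $v>j$. In each bundle choose an edge outside $X$. The lifted path must meet $X$, so the original path contains a vertex of $C$. Conversely, two positive recursive answers give an $x$--$y$ path. So the procedure is correct.

To bound the recursion, give the query the potential $2h\,|F\cap[x,y]|+d+d'$, or $0$ if $F\cap[x,y]$ is empty. Consider the call $(c,y,F)$. If $c>f$, the number of failures in the interval drops. The potential then drops too, since $d+d'$ always lies in $[0,2h-2]$. If $c<f$, the failures and $d'$ are unchanged. But $i\le c<f$ puts $c$ in the $d$-block of $f$, so $d$ drops. The call $(x,c,F)$ is symmetric. The recursion therefore has depth at most $2h(k+1)$, and each query makes at most $4k$ calls.
\end{proof}

\subsection{Construction for general graphs}

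Let $G=(V,E)$ be the graph after subdividing the edges. It has $n=\Theta(m)$ vertices and $O(n)$ edges. The next lemma provides one level of the hierarchy. Its proof combines multiplicative weights with directed region growing~\cite{Sey95,ENSS98}.

\begin{lemma}\label{lem:forest}
Given $U\subseteq V$ and an integer $1\le\rho\le 2n$, one can find in polynomial time a set $U'\subseteq V$ with $|U'|\le|U|/\rho$, an undirected forest on $U$, and for each forest edge a closed walk of $G$ through both its ends, such that
\begin{enumerate}
\item[(a)] every vertex of $G$ lies on $O(\rho\log^3n)$ of the walks, and
\item[(b)] vertices of $U$ that are strongly connected in $G-U'$ lie in the same tree.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume $U\ne\emptyset$. Let $\kappa=c_0\rho\lceil\log n\rceil^2$ for a large constant $c_0$, and give every vertex the weight $\omega(v)=1/(n\kappa)$. Let $\dist(u,v)$ be the least weight of a $u$--$v$ path, counting both ends. Start with the edgeless forest. While two vertices $u,v$ in different trees have $\dist(u,v)\le1$ and $\dist(v,u)\le1$, join them by a forest edge. Its walk consists of the two shortest paths, and we multiply the weight of each vertex on this walk by $1+1/\kappa$.

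A vertex has weight at most $1$ whenever it is put on a walk. So it lies on $O(\kappa\log n)$ walks, which proves (a). Each step adds at most $2/\kappa$ to the total weight. Hence the final total is $W\le3|U|/\kappa\le n$.

We now keep the weights fixed and build $U'$, starting from the empty set. Suppose that an SCC $Q$ of $G-U'$ has distinct vertices $u,v$ with $\dist_Q(u,v)>1$, where distances are taken in $G[Q]$. The sets $\{z:\dist_Q(u,z)\le\frac12\}$ and $\{z:\dist_Q(z,v)\le\frac12\}$ are disjoint. By symmetry under reversal of all edges, assume that the first has at most $|Q|/2$ vertices. For $0<r\le\frac12$ put
$$A_r=\{z\in Q:\dist_Q(u,z)<r\},\qquad \partial_r=\{z\in Q:\dist_Q(u,z)-\omega(z)<r\le\dist_Q(u,z)\}.$$
Every edge of $G[Q]$ leaving $A_r$ ends in $\partial_r$. Also $\partial_r\ne\emptyset$, as it meets a shortest $u$--$v$ path. So the function $\gamma(r)=\int_0^r|\partial_t|\,dt$ satisfies $r\le\gamma(r)\le\omega(A_r\cup\partial_r)\le n$. Integrating $\gamma'/\gamma$ over $[\frac14,\frac12]$ shows that some $r$ in this interval has
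$$|\partial_r|\le4\ln(4n)\,\gamma(r)\le4\ln(4n)\,\omega(A_r\cup\partial_r).$$
Add $\partial_r$ to $U'$, charge $4\ln(4n)\,\omega(z)$ to each $z\in A_r\cup\partial_r$, and repeat.

A charged vertex is either deleted, or its new SCC lies in $A_r$ and so has at most half the previous size. Hence each vertex is charged $O(\log n)$ times. This gives $|U'|=O(W\log^2n)$, which is at most $|U|/\rho$ if $c_0$ is large. At the end, any two distinct vertices of an SCC of $G-U'$ are within distance $1$ in both directions. The stopping rule for the forest then gives (b).
\end{proof}

\paragraph*{The hierarchy}
Fix a constant integer $\ell\ge1$ and let $\rho=\lfloor n^{1/\ell}\rfloor+1$. Put $U_1=V$. Applying Lemma~\ref{lem:forest} to $U_i$ gives a forest $\T_i$ and a set $U_{i+1}$. Since $\rho^\ell>n$, the set $U_{\ell+1}$ is empty. The \emph{level} of $v$ is the largest $i$ with $v\in U_i$. Let $G_i$ be the subgraph induced by the vertices of level at most $i$.

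A \emph{cluster} is a singleton or an SCC of some $G_i$. The clusters form a laminar family, and every vertex lies in at most $\ell+1$ of them. Let $Q$ be a non-singleton cluster whose highest level is $i$. Then $Q$ is an SCC of $G_i$, and we call its vertices of level $i$ its \emph{pivots}. Since $Q$ is disjoint from $U_{i+1}$, Lemma~\ref{lem:forest}(b) shows that all its pivots lie in one tree of $\T_i$. We call this the \emph{tree of $Q$}.

We order $V$ as follows. List the SCCs of $G$ topologically. Inside a non-singleton cluster $Q$, list the pivots first. Then list topologically the SCCs of what remains of $G[Q]$, which are again clusters, and recurse into them. Every cluster becomes an interval. An edge is \emph{backward} if its head precedes its tail.

\begin{observation}\label{obs:back}
If $(u,v)$ is backward, then some cluster contains both $u$ and $v$, and $v$ is a pivot of the smallest such cluster.
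\end{observation}
\begin{proof}
Edges between different SCCs of $G$ are not backward, so a smallest common cluster $Q$ exists. If $v$ is not a pivot of $Q$, then neither is the later vertex $u$. By minimality of $Q$ they lie in different SCCs of the remainder of $G[Q]$, which contradicts the topological order.
\end{proof}

\paragraph*{Construction of the DAG}
For each $i$, list $U_i$ tree by tree, each tree of $\T_i$ in preorder from an arbitrary root. A \emph{canonical set} is a dyadic interval of one of these $\ell$ lists. Every singleton is canonical, every vertex lies in $O(\log n)$ canonical sets, and every interval of a list is a union of $O(\log n)$ canonical sets.

The graph $\D$ has a vertex for each cluster, and vertices $s_J$ and $t_J$ for each canonical set $J$. It has an edge
\begin{itemize}
\item from $Q$ to $Q'$, if $Q$ entirely precedes $Q'$ and $G$ has an edge from $Q$ to $Q'$;
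\item from $s_J$ to $Q$, if $Q$ meets $J$;
\item from $Q$ to $t_J$, if $Q$ meets $J$ or $G$ has an edge from $Q$ to $J$.
\end{itemize}
This graph is acyclic and has $O(n\log n)$ vertices and edges. We apply Lemma~\ref{lem:dag} to it with $k'=(\ell+1)k$ failures. For each vertex of $G$ we store the clusters that contain it and the forest edges whose walks contain it. We also store the tree of each cluster and the interval of each subtree. This takes $O(n\rho\log^3n)$ words.

\paragraph*{Query procedure}
Given $(x,y,F)$, call a cluster \emph{damaged} if it meets $F$. The set $\widehat F$ of damaged clusters has size at most $k'$.

Consider each tree of a damaged non-singleton cluster. Delete its edges whose walks meet $F$, and cut the interval of the tree at both ends of the subtree below each deleted edge. If $t$ edges are deleted we get at most $2t+1$ intervals, each inside one component of the remaining tree. A failed vertex has lost all its tree edges, so it forms an interval by itself, which we discard. Split the other intervals into canonical sets. Let $\J$ consist of all these sets, together with $\{x\}$ and $\{y\}$. It has three properties:
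\begin{enumerate}
\item[(i)] $|\J|=O(k\rho\log^4n)$, by Lemma~\ref{lem:forest}(a);
\item[(ii)] each member of $\J$ lies inside one SCC of $G-F$, because the walks of the remaining tree edges avoid $F$;
\item[(iii)] each non-failed pivot of a damaged cluster lies in a member of $\J$.
\end{enumerate}
Form a digraph on $\J$ with an edge $J\to J'$ whenever $s_J$ reaches $t_{J'}$ in $\D-\widehat F$. Report whether $\{x\}$ reaches $\{y\}$ in this digraph.

\begin{claim}
The procedure is correct.
\end{claim}
\begin{proof}
An undamaged cluster is strongly connected in $G-F$. So an edge $J\to J'$ gives a path in $G-F$ from a vertex of $J$ to a vertex of $J'$. By (ii) such paths can be joined, and a positive answer is correct.

Conversely, let $P$ be an $x$--$y$ path in $G-F$. Call an edge of $P$ \emph{special} if it is backward and the smallest cluster containing its ends is damaged. By Observation~\ref{obs:back} and (iii), the head of a special edge lies in a member of $\J$.

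For $u\in P$ let $Q(u)$ be the largest undamaged cluster containing $u$. Consider a non-special edge $(u,v)$ of $P$. If it is backward, its ends share an undamaged cluster, so $Q(u)=Q(v)$. If it is not backward, then either $Q(u)=Q(v)$, or $Q(u)$ entirely precedes $Q(v)$ and $\D$ has an edge between them.

Cut $P$ at the heads of its special edges. Suppose a resulting subpath starts in $J\in\J$ and ends in $J'\in\J$. Only its last edge can be special, and in that case $\D$ has an edge from the cluster $Q(u)$ of its tail $u$ to $t_{J'}$. So the clusters $Q(u)$ along the subpath give an $s_J$--$t_{J'}$ path in $\D-\widehat F$. Hence $\{x\}$ reaches $\{y\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Take $h=\ell=\lceil3/\eta\rceil$. We use $O((m\log m)^{2/h})=O(m^\eta)$ cut oracles with parameter $k'$, on graphs with $O(m\log m)$ vertices, and $O(m^{1+\eta})$ further words. A query makes $|\J|^2=O(k^2m^\eta)$ queries to $\D$. By Lemma~\ref{lem:dag}, each of these needs $k^{O(k)}$ cut queries.
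\end{proof}

\section{Cut Oracles}

In this section we prove Theorem~\ref{thm:cut}. Let $R$ be the given multigraph. We may assume that $N$ is large and $k\le\log N$, since otherwise a table of all answers is small enough. Fix a prime $p=\Theta(N^{10})$, and put
$$K=k+1,\qquad H=\lfloor N^{1/18}/K\rfloor,\qquad B=\lceil N/H^{0.9}\rceil .$$

A pair $(x,y)$ is \emph{light} if $x\neq y$ and $\lambda(x,y)\le k$. For a light pair, let $S(x,y)$ be the intersection of the source sides of all minimum $x$--$y$ cuts. By submodularity it is itself such a side. For other pairs put $S(x,y)=\emptyset$. Draw the vectors $\phi_y$ of Lemma~\ref{lem:coding} for every $y$, and define
$$C(x,y)=\delta^+(S(x,y)),\qquad L(x,y)=\spn\phi_y(C(x,y)).$$
Note that $\dim L(x,y)\le k<K$.

\subsection{Landmarks and summaries}

Choose \emph{landmarks} $w_1,\ldots,w_H$ independently and uniformly among the vertices. The \emph{summary} of a vertex $z$ towards $y$ is the subspace
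$$I(y,z)=\bigcap_{i:\ z\in S(w_i,y)}L(w_i,y),$$
where an empty intersection is $\Fp^K$. Let $\Bad(x,y)=\{z\in S(x,y): I(y,z)\not\subseteq L(x,y)\}$. We show that bad vertices are rare, that summaries are cheap to compute, and that they lead to small cuts. The first proof is the sampling argument of Clarkson and of G\"artner and Welzl~\cite{Cla95,GW01}.

\begin{lemma}\label{lem:bad}
The expected number of pairs $(x,y)$ with $|\Bad(x,y)|>B$ is at most $KN^2/H^{0.1}$.
\end{lemma}
\begin{proof}
Fix $y$, $z$ and the vectors $\phi_y$, and draw one more uniform vertex $w_0$. Consider the indices $i\in\{0,\ldots,H\}$ with $z\in S(w_i,y)$. Call such an index \emph{essential} if omitting it changes the intersection of their subspaces $L(w_i,y)$. Some $K$ or fewer of these subspaces already have the same intersection, and they must include every essential index. By symmetry, index $0$ is essential with probability at most $K/(H+1)$.

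Index $0$ is essential exactly when $z\in\Bad(w_0,y)$. Hence the expectation of $\sum_{x,y}|\Bad(x,y)|$ is at most $KN^3/H$. Dividing by $B$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:summary}
There is a structure of size $\mathrm{poly}(k)N^{2-0.063/18}$ that, with probability $1-O(N^{-3})$, returns a basis of $I(y,z)$ for every pair $(y,z)$, in time $\tO(N^{0.437/18})$ each.
\end{lemma}
\begin{proof}
We first express the condition $z\in S(w_i,y)$ by an inner product. Apply Lemma~\ref{lem:coding} to the reverse of $R$ with destination $w_i$. For $v\ne w_i$ let $A_i(v)$ be the span of the resulting vectors on the edges that enter $v$ in $R$, and put $A_i(w_i)=\Fp^K$.

Let $(w_i,y)$ be light and $z\neq w_i$. By the definition of $S(w_i,y)$, it contains $z$ exactly when separating $w_i$ from both $y$ and $z$ takes more than $\lambda(w_i,y)$ edges. Apply Lemma~\ref{lem:coding}(b) to $\delta^-(y)$ and to $\delta^-(y)\cup\delta^-(z)$. Since $\lambda(w_i,y)<K$, with probability at least $1-2KN/p$ we get
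$$z\in S(w_i,y)\iff A_i(z)\not\subseteq A_i(y).$$
This also holds for $z=w_i$.

Choose $a_{i,y}$ uniformly from $A_i(y)^\perp$ if $(w_i,y)$ is light, and put $a_{i,y}=0$ otherwise. Choose $b_{i,z}$ uniformly from $A_i(z)$. Given the equivalence above, $\langle a_{i,y},b_{i,z}\rangle$ is zero if $z\notin S(w_i,y)$, and is nonzero with probability at least $1-2/p$ if $z\in S(w_i,y)$.

Next let $P_{i,y}$ be a $K\times K$ matrix whose rows are independent and uniform in $L(w_i,y)^\perp$, and put
$$M(y,z)=\sum_{i=1}^H\langle a_{i,y},b_{i,z}\rangle\,P_{i,y}.$$
Suppose the nonzero coefficients are exactly those with $z\in S(w_i,y)$. Then the rows of $M(y,z)$ are independent and uniform in the sum of the corresponding spaces $L(w_i,y)^\perp$, which is $I(y,z)^\perp$. They span it with probability at least $1-K/p$, and then $\ker M(y,z)=I(y,z)$. A union bound over all $i,y,z$ gives the stated probability.

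For a fixed position $(\alpha,\beta)$ we have
$$M(y,z)[\alpha,\beta]=\sum_{i=1}^H\sum_{t=1}^K\big(a_{i,y}[t]\,P_{i,y}[\alpha,\beta]\big)\cdot b_{i,z}[t].$$
This is entry $(y,z)$ of the product of an $N\times HK$ matrix and an $HK\times N$ matrix, and $HK\le N^{1/18}$. We view their entries as integers in $[0,p)$ and apply Theorem~\ref{thm:av} to each of the $K^2$ positions. A query reads $K^2$ entries, reduces them modulo $p$, and computes the kernel.
\end{proof}

For a subspace $\Lambda\subseteq\Fp^K$, call $z$ \emph{closed} if $I(y,z)\subseteq\Lambda$, and \emph{open} otherwise.

\begin{lemma}\label{lem:finish}
There is a structure of size $\mathrm{poly}(k)NH^2$ for which the following holds with probability $1-O(N^{-3})$. Given any $y$ and any $\Lambda$ of dimension at most $k$, in time $\mathrm{poly}(k)H^2$ it either gives up, or returns a set of at most $k$ edges meeting every path from a closed vertex to $y$. It does not give up if $\Lambda\subseteq L(x,y)$ for some light pair $(x,y)$.
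\end{lemma}
\begin{proof}
For each $y$ store the edge set $T=\bigcup_iC(w_i,y)$ with its vectors $\phi_y$. Let $T_\Lambda=\{e\in T:\phi_y(e)\in\Lambda\}$.

Every path from a closed vertex $z$ to $y$ contains an edge of $T_\Lambda$. Indeed, since $\dim\Lambda<K$, at least one set $S(w_i,y)$ contains $z$. The intersection of all such sets contains $z$ but not $y$, so the path leaves it by some edge $e$. This edge leaves one of the sets, so $e\in T$. Its tail lies in all of them, so Lemma~\ref{lem:coding}(a) gives $\phi_y(e)\in I(y,z)\subseteq\Lambda$.

With probability $1-O(N^{-3})$, Lemma~\ref{lem:coding}(b) holds for all sets $C(x,y)$ and $C(x,y)\cup\{e\}$. Suppose then that $\Lambda\subseteq L(x,y)$, and write $C=C(x,y)$. An edge $e\in T_\Lambda$ does not enlarge the span of $\phi_y(C)$, whose dimension is below $K$. Hence $\mu_y(C\cup\{e\})=\mu_y(C)$. By submodularity, $\mu_y(T_\Lambda)\le\mu_y(C\cup T_\Lambda)=\mu_y(C)\le k$.

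It remains to find a minimum cut between $T_\Lambda$ and $y$ quickly. Apply Theorem~\ref{thm:kw} in the line graph of $R$ to the sets $T$ and $\delta^-(y)$, and add these two sets to the result. We get a set $Z$ of $O(k^3H)$ edges. Store the digraph on $Z$ that has an arc from $e$ to $e'$ whenever the line graph has a path from $e$ to $e'$ with no inner vertex in $Z$. A subset of $Z$ separates $T_\Lambda$ from $\delta^-(y)$ in this digraph exactly when it does so in the line graph, and $Z$ contains a minimum such cut. So $k+1$ augmenting-path searches in the stored digraph either find a cut of size at most $k$, or show that $\mu_y(T_\Lambda)>k$. In the latter case we give up.
\end{proof}

\subsection{The pruned search}

We adapt the path-reversal technique of local cut algorithms~\cite{CHILP17,FNYSY20}. The new feature is that the search also learns a subspace of $L(x,y)$, which it uses for pruning.

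\paragraph*{Description of one trial}
Given $(x,y)$, start with $\Lambda=\{0\}$ and with no edge reversed. Perform at most $2k+1$ rounds. In each round, search from $x$ in the current orientation of $R$. From an open vertex follow all edges that currently leave it. From a closed vertex follow only the \emph{reversed} edges that currently leave it. The round ends as soon as one of the following happens.
\begin{enumerate}
\item The search finds $y$. Flip all edges on the search-tree path from $x$ to $y$.
\item The search has found $2B$ open vertices. Pick one of them, $z$, uniformly, and toss a fair coin. On heads, flip all edges on the search-tree path from $x$ to $z$. On tails, replace $\Lambda$ by $\Lambda+I(y,z)$, and abandon the trial if its dimension exceeds $k$.
\item The search is exhausted, having visited a set $A$. Let $X$ be the set of edges of $R$, in their original orientation, from an open vertex of $A$ to a vertex outside $A$. Ask Lemma~\ref{lem:finish} for a set $Y$. If it gives one and $|X|\le k$, output $X\cup Y$. In any case the trial ends.
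\end{enumerate}

\begin{lemma}\label{lem:trial}
Assume that the structures of Lemmas~\ref{lem:summary} and~\ref{lem:finish} are correct.
\begin{enumerate}
\item[(a)] A trial takes time $\tO(BN^{0.437/18}+H^2)$.
\item[(b)] Any output is a set of at most $2k$ edges that meets every $x$--$y$ path.
\item[(c)] If $(x,y)$ is light and $|\Bad(x,y)|\le B$, a trial has an output with probability at least $16^{-k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Every non-reversed edge of a search-tree path leaves an open vertex. So a round creates at most $2B$ reversed edges, and there are always $O(kB)$ of them. Every visited vertex other than $x$ is reached from an open vertex or by a reversed edge. Hence a round visits $O(kB)$ vertices, and computes one summary for each. Recall that $k\le\log N$.

(b) In case 3 we have $x\in A$ and $y\notin A$, so an $x$--$y$ path has an edge leaving $A$. If the tail of this edge is open, the edge lies in $X$. If the tail is closed, the rest of the path meets $Y$.

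(c) Let $\Phi$ be the current set of reversed edges. Consider any vertex set $S\ni x$. Flipping a path from $x$ lowers the current out-degree of $S$ by one if the path ends outside $S$, and leaves it unchanged otherwise. Therefore
\begin{equation}\label{eq:flow}
|\Phi\cap\delta^+(S)|-|\Phi\cap\delta^-(S)|=\text{the number of flipped paths that ended outside }S,
\end{equation}
where $\delta^+$ and $\delta^-$ refer to the original orientation.

Call a round \emph{good} if it flips a path that ends outside $S(x,y)$, or adds to $\Lambda$ a summary contained in $L(x,y)$. A round of case 1 is always good. In case 2, the vertex $z$ avoids $\Bad(x,y)$ with probability at least $1/2$. For such $z$, heads is good if $z\notin S(x,y)$, and tails is good if $z\in S(x,y)$. So the round is good with probability at least $1/4$, whatever happened before.

Suppose all rounds so far were good. By~\eqref{eq:flow} for $S(x,y)$, at most $\lambda(x,y)\le k$ paths have been flipped. Every addition raises $\dim\Lambda$, because $z$ is open, and keeps $\Lambda\subseteq L(x,y)$. So there have been at most $k$ additions. It follows that with probability at least $4^{-2k}$ the trial reaches case 3 after good rounds only, and within $2k+1$ rounds.

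At that point Lemma~\ref{lem:finish} returns a set $Y$. The search follows reversed edges from all visited vertices, so $\Phi\cap\delta^-(A)=\emptyset$. Then~\eqref{eq:flow} for $A$ gives $|\Phi\cap\delta^+(A)|\le k$. Every edge of $X$ is reversed, since otherwise the search would have followed it. Hence $|X|\le k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Store $R$, the structures of Lemmas~\ref{lem:summary} and~\ref{lem:finish}, and the random choices for $16^k\lceil3\ln N\rceil$ independent trials. The \emph{tentative answer} for $(x,y)$ is the first output of these trials, or \robust\ if there is none. During preprocessing we check the tentative answers of all pairs by maximum flow computations. For each pair whose tentative answer is invalid, we store a valid answer in a sorted table. A query consults the table first, so the oracle is deterministic and always correct.

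Suppose the two structures are correct. By Lemma~\ref{lem:trial}, a pair then enters the table only if it is light and all trials fail. If $|\Bad(x,y)|\le B$, this has probability at most $N^{-3}$. By Lemma~\ref{lem:bad}, the table therefore has $O(KN^2/H^{0.1})$ entries in expectation. We restart the construction if it has more than twice this bound, which gives at most two attempts in expectation.

The size is $2^{O(k)}\cdot\tO(N^{2-0.063/18}+N^{2-0.1/18}+N^{1+1/9})$, which is at most $2^{O(k)}N^{1.997}$. The query time is $2^{O(k)}\cdot\tO(N^{1-0.9/18+0.437/18})$, which is at most $2^{O(k)}N^{0.975}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k>\log m/\log\log m$, then $m\le k^{O(k)}$, and we store $G$ and search it. Otherwise $2^{O(k)}=m^{o(1)}$. We combine Theorem~\ref{thm:reduction}, for $\eta=0.001$, with Theorem~\ref{thm:cut}. This gives size $m^{1.998+o(1)}$, query time $k^{O(k)}m^{0.976+o(1)}$, and expected polynomial construction time.
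\end{proof}

\section{Application to Batches of Updates}

The oracle also handles edges that are added at query time, for example as repairs.

\begin{theorem}
The oracle of Theorem~\ref{thm:main} answers the following query in time $k^{O(k)}m^{0.98}$. Given $x$, $y$, a set $F$ of at most $k$ failures, and a set $E'\subseteq V\times V$ of at most $k$ new edges, decide whether $x$ reaches $y$, and whether $x$ and $y$ are strongly connected, in the updated graph.
\end{theorem}
\begin{proof}
Discard the new edges that have a failed end. Take as terminals $x$, $y$ and the ends of the remaining new edges. With $O(k^2)$ queries, compute the reachability relation among the terminals in $G-F$, and add the new edges to it. A path of the updated graph splits at its new edges into paths of $G-F$ between terminals. So this small digraph has the same reachability among the terminals as the updated graph.
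\end{proof}

\section{Conclusion}

All-pairs reachability in sparse digraphs can tolerate any constant number of failures with truly subquadratic space and truly sublinear query time, and the savings in the exponents do not depend on the number of failures. These savings are small, and the constant in $k^{O(k)}$ is large. By Theorem~\ref{thm:reduction}, any better static cut oracle for acyclic graphs improves the exponents with an arbitrarily small loss.

Two questions remain open. Can the query time depend only polynomially on $k$, as it does with quadratic space~\cite{BS19}? And is sublinear query time possible with near-linear space?

\end{document}
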